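\documentclass[10pt, a4paper, oneside]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ic}{\mathbf{i}}
\newcommand{\st}{\;:\;}
\newcommand{\norm}[1]{\| #1 \|}
\newcommand{\pair}[2]{\langle #1, #2 \rangle}
\newcommand{\smat}[4]{\left(\begin{smallmatrix} #1 & #2 \\ #3 & #4 \end{smallmatrix}\right)}
\newcommand{\SL}{{\mathrm{SL}(2,\R)}}
\newcommand{\SO}{{\mathrm{SO}(2,\R)}}
\newcommand{\Teich}{\mathrm{Teich}}
\newcommand{\boC}{\mathcal{C}}
\newcommand{\boE}{\mathcal{E}}
\newcommand{\boV}{\mathcal{V}}
\newcommand{\Ab}{\bar A}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\tr}{tr}

\newtheorem*{mainthm}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
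\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title[Infinitely many small eigenvalues in moduli space]
{Infinitely many small eigenvalues of the Laplacian in moduli space, and
moments of the Kontsevich--Zorich cocycle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\mu$ be an ergodic $\SL$-invariant probability measure on a moduli
space of translation surfaces. Avila and Gou\"ezel proved that the spectrum
of the foliated Laplacian of $\mu$ is discrete in $(0,1/4)$, and left open
whether it can accumulate at $1/4$. We show that it does, as soon as $\mu$
has rank at least two. The eigenvalues we find are given by a formula: if
the $n$-th moment of the non-tautological part of the Kontsevich--Zorich
cocycle grows at exponential rate $\Lambda(n)$, then the complementary
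series of parameter $\Lambda(n)-n+1$ occurs in $L^2(\mu)$ for every even
$n\geq 2$. In particular, Yoccoz's extension of Selberg's eigenvalue
conjecture fails for every stratum of Abelian differentials of genus at
least two, and the Masur--Veech measures have no uniform spectral gap.
\end{abstract}

\maketitle

\section{Introduction}

On a hyperbolic surface of finite area, the spectrum of the Laplacian below
$1/4$ is a finite set of eigenvalues. For the modular surface this set is
$\{0\}$, and Selberg \cite{Sel} conjectured the same for all congruence
covers. An eigenvalue $(1-s^2)/4$ with $0<s<1$ corresponds to a
representation of $\SL$ in the complementary series, and contributes a term
of size $e^{-(1-s)t}$ to the correlations of the diagonal flow.

The strata of moduli spaces of translation surfaces carry an action of
$\SL$, which in genus one is the action on $\SL/\mathrm{SL}(2,\Z)$. Eskin
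and Mirzakhani \cite{EM18} proved that every ergodic invariant probability
measure $\mu$ is algebraic, i.e., comes from the Lebesgue measure of a
submanifold that is linear in period coordinates. The \emph{rank} of $\mu$
is half the number of independent absolute periods on this submanifold.
Teichm\"uller curves have rank one, while the Masur--Veech measure on a
component of a stratum of genus $g$ has rank $g$. Each such $\mu$ has a
foliated hyperbolic Laplacian $\Delta$, acting on the rotation-invariant
functions in $L^2(\mu)$.

A spectral gap for $\Delta$ was first obtained for Masur--Veech measures
\cite{AGY, AR}. Avila and Gou\"ezel \cite{AG} then proved, for every
algebraic measure and every $\delta>0$, that the spectrum in
$[0,1/4-\delta]$ is a finite set of eigenvalues of finite multiplicity. Two
questions remained. Is the spectrum finite in the whole interval $[0,1/4)$,
as it is for a lattice? And does a Masur--Veech measure have any eigenvalue
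in $(0,1/4)$? Yoccoz conjectured that it has none, even on congruence
covers, see \cite[Conjecture 1.3]{Mag}. In this direction, Magee \cite{Mag}
obtained a gap that is uniform over the congruence covers of a given
component whose level is prime to a fixed integer; he also pointed out that
no nonzero eigenvalue was known for these measures. Small eigenvalues do
exist on suitable Teichm\"uller curves \cite{AG, MW}, necessarily in finite
number, and the spectral decomposition is known for the homogeneous stratum
of twice-marked tori \cite{ALMR}.

\medskip

We answer both questions. In rank at least two, the analogy with lattices
always breaks down at $1/4$.

\begin{mainthm}
Let $\mu$ be an ergodic $\SL$-invariant probability measure of rank at
least two on a stratum of translation surfaces. The spectrum of its
Laplacian in $(0,1/4)$ is an infinite sequence of eigenvalues of finite
multiplicity, converging to $1/4$. It contains the pairwise distinct numbers
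\[
  \frac{1-(\Lambda(n)-n+1)^2}{4}, \qquad n=2,4,6,\dots,
\]
where $\Lambda(n)$ is the exponential growth rate of the $n$-th moment of
the non-tautological part of the Kontsevich--Zorich cocycle.
\end{mainthm}

The discreteness in this statement is the theorem of \cite{AG}, which we
use. What is new is the existence of the eigenvalues, their values and their
accumulation. In particular, one cannot take $\delta=0$ in \cite{AG}.

The theorem applies to every component of every stratum of genus $g\geq2$.
Since eigenfunctions lift to finite covers, Yoccoz's conjecture fails for
each of them, at every level. We also show that the $k$-th positive
eigenvalue is at most $k(1-\lambda_2)$, where $\lambda_2$ is the second
Lyapunov exponent of the cocycle. Along the hyperelliptic components,
$\lambda_2$ tends to $1$ with the genus \cite{Yu, EKMZ}. Hence the
Masur--Veech measures do not have a uniform spectral gap, which settles a
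weaker question recorded in \cite{MW}.

\medskip

Our method says nothing about measures of rank one, and we do not know
whether the spectrum below $1/4$ is finite for all of them. In higher rank,
we find at least $c\log(1/\delta)$ eigenvalues below $1/4-\delta$ for small
$\delta$, but we prove no upper bound beyond finiteness.

\section{Statements of results}

Let $S$ be a closed oriented surface, $\Sigma\subset S$ a nonempty finite
set, and $\Teich$ the Teichm\"uller space of translation structures on $S$
with prescribed cone angles at $\Sigma$. We write the period map as
$\Phi(x)=a_x+\ic b_x$, with $a_x,b_x\in H^1(S,\Sigma;\R)$. Let $p$ be the
projection from $H^1(S,\Sigma;\R)$ to $H^1(S;\R)$, and $\pair\cdot\cdot$ the
pullback by $p$ of the intersection form. The area of $x$ is
$\pair{a_x}{b_x}$.

\begin{definition}
Let $V$ be a subspace of $H^1(S,\Sigma;\R)$, let $Y$ be a connected
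component of $\Phi^{-1}(V\oplus\ic V)$, let $X\subset Y$ be the set of
surfaces of area one, and let $\Gamma$ be the stabilizer of $Y$ in the
mapping class group. Assume that $X/\Gamma$ maps properly to moduli space,
and that the Lebesgue measure of $Y$ is $\Gamma$-invariant and induces a
finite $\SL$-ergodic measure on $X/\Gamma$. The corresponding probability
measure $\mu$ is called algebraic. Its rank is $\frac12\dim p(V)$.
\end{definition}

These are the admissible measures of \cite{AG}, described on one component
of the lift of their support. Every ergodic invariant probability measure
is of this form \cite{EM18}. The space $p(V)$ is symplectic \cite{AEM}, so
the kernel of $\pair\cdot\cdot$ on $V$ is $R=V\cap\ker p$. From now on,
$\mu$ is an algebraic measure of rank at least two, and $d=\dim V$.

Let $\Delta$ be the Laplacian of curvature $-1$ along the $\SL$-orbits,
acting on $L^2(\SO\backslash X/\Gamma,\mu)$. It is the restriction of the
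Casimir operator $\Omega$ of $L^2(X/\Gamma,\mu)$ to $\SO$-invariant
functions. We will use the following result.

\begin{thm}[{\cite[Theorem 2.3 and \S3.4]{AG}}]
\label{thm_AG}
The spectra of $\Delta$ and $\Omega$ coincide in $(0,1/4)$. For every
$\delta>0$, the spectrum of $\Delta$ in $(0,1/4-\delta)$ is a finite set of
eigenvalues of finite multiplicity.
\end{thm}

For $x\in Y$, let $V^0_x=\{w\in V\st \pair{a_x}{w}=\pair{b_x}{w}=0\}$. This
space contains $R$, is constant along $\SL$-orbits, and
$V=\R a_x\oplus\R b_x\oplus V^0_x$. The quotient $V^0_x/R$ is symplectic,
and it is nonzero by the rank assumption. We use the norm of \cite{AGY} and
its quotient by $R$:
\[
  \norm{v}_x=\sup_\sigma\frac{|v(\sigma)|}{|\Phi(x)(\sigma)|},
  \qquad |v|_x=\min_{\rho\in R}\norm{v+\rho}_x,
\]
the supremum being over the saddle connections of $x$. These depend
continuously on $x$ and are $\Gamma$-equivariant. As $x$ and $gx$ have the
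same saddle connections,
\begin{equation}
\label{eq_lip}
  \norm{v}_{gx}\leq\norm{g}\,\norm{v}_x, \qquad |v|_{gx}\leq\norm{g}\,|v|_x
  \qquad (g\in\SL).
\end{equation}
Let $g_t=\smat{e^t}00{e^{-t}}$. Let $A_t(x)$ be the identity of $V^0_x$,
with the norm $\norm\cdot_x$ at the source and $\norm\cdot_{g_tx}$ at the
target, and let $\Ab_t(x)$ be the induced map on $V^0_x/R$. Then $\Ab_t$ is
the non-tautological part of the Kontsevich--Zorich cocycle on $p(V)$, and
$\norm{\Ab_t}\leq\norm{A_t}\leq e^t$ for $t\geq 0$. For $q\geq0$, set
\begin{equation}
\label{eq_Lambda}
  \Lambda(q)=\sup_K\ \limsup_{t\to\infty}\frac1t
  \log\int_{K\cap g_{-t}K}\norm{\Ab_t}^q\dd\mu,
  \qquad s(q)=\Lambda(q)-q+1,
\end{equation}
where $K$ ranges over the compact subsets of $X/\Gamma$. Any other
continuous norm, for instance the Hodge norm, gives the same $\Lambda$.

\begin{thm}
\label{thm_main}
Let $\mu$ be an algebraic measure of rank at least two.
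\begin{enumerate}
\item On $[1,\infty)$, the function $s$ is strictly decreasing and tends to
$0$, and $c^q\leq s(q)<1$ for some $c>0$.
\item For every even $n\geq2$, the number $(1-s(n)^2)/4$ is an eigenvalue of
$\Delta$.
\end{enumerate}
\end{thm}

Theorems \ref{thm_AG} and \ref{thm_main} give the Main Theorem. Let
$\lambda_2$ be the almost sure limit of $\frac1t\log\norm{\Ab_t}$, i.e., the
second Lyapunov exponent of the cocycle on $p(V)$.

\begin{cor}
Let $\nu_1\leq\nu_2\leq\cdots$ be the eigenvalues of $\Delta$ in $(0,1/4)$.
There is $c>0$ such that $\nu_k\leq 1/4-c^k$ and
$\nu_k\leq k(1-\lambda_2)$ for all $k\geq1$.
\end{cor}
\begin{proof}
Theorem \ref{thm_main} gives $\nu_k\leq(1-s(2k)^2)/4$, whence the first
bound. If $\mu(K)\geq3/4$ then $\mu(K\cap g_{-t}K)\geq1/2$ for all $t$, so
$\Lambda(q)\geq q\lambda_2$. Therefore
$\nu_k\leq(1-s(2k))/2\leq k(1-\lambda_2)$.
\end{proof}

\emph{Quadratic differentials.}
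The orientation double cover sends an ergodic invariant measure on a stratum
of quadratic differentials to an algebraic measure, and eigenfunctions can
be pulled back (see \cite[Section 2]{AG}). For the Liouville measure on the
unit cotangent bundle of the moduli space of genus $g$ surfaces with $m$
punctures, the rank is $3g-3+m$. This measure therefore has infinitely many
eigenvalues in $(0,1/4)$ whenever $3g-3+m\geq2$.

\smallskip

\emph{Notations.}
We write $h_r=\smat1r01$, so that $g_th_r=h_{e^{2t}r}g_t$. In the
coordinates $(a,b)$, we have $g_t(a,b)=(e^ta,e^{-t}b)$ and
$h_r(a,b)=(a+rb,b)$. Compact subsets of $X/\Gamma$ are identified with their
preimages in $X$, and denoted by $K$, $K_1$, and so on. The lift of $\mu$ to
$X$ is $\tilde\mu$. Integrals over $Y$ or $Y/\Gamma$ are for Lebesgue
measure. The values of the positive constants $c$ and $C$ may vary, and
$u\asymp v$ means $cv\leq u\leq Cv$. Statements of \cite{AG} are numbered as
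in its arXiv version of November 2010.

\smallskip

\emph{Sketch of the proof.}
Take a test function that is an $n$-th derivative in a stable direction, and
another one that is an $n$-th derivative in an unstable direction. The two
vector fields can be chosen linear in period coordinates, and they then
satisfy the commutation relations of $\mathfrak{sl}_2$. After integrating by
parts, the main term of the correlation is a fixed differential operator in
$t$, applied to the average of the $n$-th power of a coefficient of
$e^{-t}\Ab_t$. The error is controlled by the moment of order $n+1$. For
even $n$ this average has no cancellation, so its Laplace transform is
singular at $\Lambda(n)-n$. If this point lies in $(-1,0)$, the singularity
can only come from the complementary series.

It remains to see that $\Lambda(n)>n-1$. An excursion of length $t$ in the
cusp associated to a cylinder has probability about $e^{-t}$, and twists the
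cylinder about $e^t$ times. It contributes $e^{(n-1)t}$ to the $n$-th
moment, which is exactly the threshold. Excursions can be concatenated at a
bounded cost, and the freedom in choosing their lengths makes the inequality
strict.

Several of these ideas have earlier models. Differentiation along the stable
and unstable directions is used to relate different Ruelle resonances in
\cite{DFG} for hyperbolic manifolds, and in \cite{FGL} for pseudo-Anosov
maps. The gain from concatenation is the mechanism behind Beardon's theorem
\cite{Bea} that a non-elementary Fuchsian group with a cusp has critical
exponent larger than $1/2$.

\medskip

Section \ref{sec_general} deduces Theorem \ref{thm_main} from four
propositions. The one on correlations is proved in Section
\ref{sec_correlations}, the two upper bounds on moments in Section
\ref{sec_recurrence}, and the lower bound in Section \ref{sec_lower}.

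\section{Proof of the main theorem: from moments to eigenvalues}
\label{sec_general}

\subsection{The main estimates}

\begin{prop}
\label{prop_upper}
We have $\limsup_{q\to\infty}s(q)\leq0$.
\end{prop}

\begin{prop}
\label{prop_lower}
There is $c>0$ such that $s(q)\geq c^q$ for all $q\geq1$.
\end{prop}

Our error terms involve relative periods, through the quantity
\[
  \theta_t(x)=e^{-t}\max\bigl(1,\norm{A_t(x)},\norm{A_t(x)^{-1}}\bigr)
  \in[e^{-t},1].
\]
The next statement shows that they do not increase the growth rate.

\begin{prop}
\label{prop_rel}
For every $q\geq1$ and every compact set $K$,
\[
  \limsup_{t\to\infty}\frac1t\log\int_{K\cap g_{-t}K}\theta_t^q\dd\mu
  \leq\max(s(q),0)-1.
\]
\end{prop}

The last proposition links moments to correlations. Let
\[
  \Pi_n(z)=n!\,(z+d+n-1)(z+d+n)\cdots(z+d+2n-2).
\]

\begin{prop}
\label{prop_corr}
Let $n\geq2$ be even, let $\phi\in C_c^\infty(Y)$ be nonnegative, and let
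$\chi=\sum_{\gamma\in\Gamma}\phi\circ\gamma^{-1}$. There exist
$f_1,f_2\in C_c^\infty(Y/\Gamma)$, a compact set $K$, and a smooth function
$G:[0,\infty)\to[0,\infty)$, bounded together with each of its derivatives,
such that for all $t\geq0$
\begin{gather}
\label{eq_corr}
  \int_{Y/\Gamma}f_1\cdot f_2\circ g_t
  =\Pi_n\Bigl(\frac{\mathrm d}{\mathrm dt}\Bigr)G(t)
  +O\Bigl(\int_{K\cap g_{-t}K}\theta_t^{n+1}\dd\mu\Bigr),
  \\
\label{eq_G}
  G(t)\asymp e^{-nt}\int_{Y/\Gamma}\chi\cdot\chi\circ g_t\cdot\norm{\Ab_t}^n.
\end{gather}
\end{prop}

\subsection{Holomorphic extensions of Laplace transforms}

The cone $Y/\Gamma$ is the product of $X/\Gamma$ and a half-line on which
$\SL$ acts trivially. Hence the Casimir operator has the same spectrum
$\sigma(\Omega)\subset\R$ on $L^2(Y/\Gamma)$ and on $L^2(X/\Gamma,\mu)$. The
open set
\[
  D=\{z\in\C\st\Re z>-1,\ (1-(z+1)^2)/4\notin\sigma(\Omega)\}
\]
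contains every non-real $z$ with $\Re z>-1$. The following lemma rests on
the differential equation for correlations used by Ratner \cite{Rat}.

\begin{lem}
\label{lem_laplace}
Let $f_1,f_2\in C_c^\infty(Y/\Gamma)$. There is a holomorphic function $F$
on $D$ such that
$F(z)=\int_0^\infty e^{-zt}\bigl(\int f_1\cdot f_2\circ g_t\bigr)\dd t$ for
all $z\in D$ with $\Re z>0$.
\end{lem}
\begin{proof}
The action is generated by the vector fields
$L=a\cdot\partial_a-b\cdot\partial_b$, $N=b\cdot\partial_a$ and
$\tilde N=a\cdot\partial_b$, and $4\Omega=-L^2-2L-4N\tilde N$. For a smooth
vector $u\in L^2(Y/\Gamma)$, let $y_u(t)=\int f_1\cdot u\circ g_t$. Since
$(Nu)\circ g_t=e^{-2t}N(u\circ g_t)$, an integration by parts gives
\[
  y_u''+2y_u'+y_{4\Omega u}=4e^{-2t}\int Nf_1\cdot(\tilde Nu)\circ g_t.
\]
For $z\in D$, the operator $T_z=(z^2+2z+4\Omega)^{-1}$ is bounded, depends
holomorphically on $z$, and commutes with $\SL$. Take $u=T_zf_2$. For
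$\Re z>0$, the Laplace transform at $z$ of the above equation shows that the
Laplace transform of $y_{f_2}$ equals
\[
  (z+2)\int f_1\cdot T_zf_2+\int f_1\cdot T_zLf_2
  +4\int_0^\infty e^{-(z+2)t}
  \Bigl(\int Nf_1\cdot(T_z\tilde Nf_2)\circ g_t\Bigr)\dd t.
\]
This expression is holomorphic on $D$.
\end{proof}

\subsection{Proof of Theorem \ref{thm_main}}

By H\"older's inequality, $s$ is convex on $[0,\infty)$, and $s(0)=1$. By
Propositions \ref{prop_upper} and \ref{prop_lower}, it is at least $c^q$ on
$[1,\infty)$ and tends to $0$. Convexity then forces $s$ to be strictly
decreasing, and smaller than $1$ on $[1,\infty)$. This is the first part.

Let $n\geq2$ be even. Given $\phi$ as in Proposition \ref{prop_corr}, let
$z_\phi$ be the abscissa of convergence of the Laplace transform $\hat G$ of
$G$. By \eqref{eq_G}, $z_\phi\leq\Lambda(n)-n=s(n)-1$. Conversely, given a
compact set $K_1$, choose $\phi$ so that $\chi(\lambda g_rx)\geq1$ for
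$x\in K_1$, $r\in[0,1]$ and $\lambda\in[1,2]$. By \eqref{eq_lip} and
\eqref{eq_G},
\[
  G(t')\geq ce^{-nt}\int_{K_1\cap g_{-t}K_1}\norm{\Ab_t}^n\dd\mu
  \qquad\text{for all }t'\in[t,t+1].
\]
Therefore $\sup_\phi z_\phi=s(n)-1$.

Consider any $\phi$ with $z_\phi>s(n+1)-1$. In particular
$z_\phi\in(-1,0)$. Taking Laplace transforms in \eqref{eq_corr}, we get for
$z\in D$ with $\Re z>0$
\begin{equation}
\label{eq_FG}
  F(z)=\Pi_n(z)\hat G(z)+E(z),
\end{equation}
where $E$ is the sum of a polynomial and of the Laplace transform of the
error term. By Proposition \ref{prop_rel}, $E$ is holomorphic on
$\{\Re z>s(n+1)-1\}$. By analytic continuation, \eqref{eq_FG} holds on the
quadrant $\{\Re z>z_\phi,\ \Im z>0\}$.

Assume that $z_\phi\in D$. Since $\Pi_n(z_\phi)\neq0$, the function
$(F-E)/\Pi_n$ extends $\hat G$ holomorphically to a disk around $z_\phi$.
This contradicts Landau's theorem, according to which the Laplace transform
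of a nonnegative function is singular at its abscissa of convergence
\cite[Chapter II, \S5]{Wid}. Hence $(1-(z_\phi+1)^2)/4\in\sigma(\Omega)$.

Let $z_\phi$ tend to $s(n)-1$. As $\sigma(\Omega)$ is closed, it contains
$(1-s(n)^2)/4$. This number lies in $(0,1/4)$, so it is an eigenvalue of
$\Delta$ by Theorem \ref{thm_AG}. \qed

\section{Correlations of stable and unstable derivatives}
\label{sec_correlations}

\subsection{Linear vector fields}

A decomposable bivector $B=v_1\wedge v_2$ of $V$ defines an endomorphism of
$V$, still denoted by $B$, through
$Bv=\pair v{v_2}v_1-\pair v{v_1}v_2$. If $B'=w_1\wedge w_2$ is another one,
let
\[
  \kappa=\kappa(B,B')=\det\bigl(\pair{v_i}{w_j}\bigr)_{1\leq i,j\leq2}.
\]
This is symmetric in $B$ and $B'$. It is the nondegenerate pairing on
$\bigwedge^2p(V)$ induced by the symplectic form. Since
$\pair{B'v_1}{v_2}=-\pair{B'v_2}{v_1}=\kappa$ and $\pair{B'v}{v}=0$, we have
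\begin{equation}
\label{eq_BB}
  \tr(B'B)=2\kappa,\qquad BB'B=\kappa B,\qquad B'BB'=\kappa B'.
\end{equation}
Denoting by $\iota_u$ the contraction with the linear form $\pair u\cdot$,
one also checks by expanding the right hand side that
\begin{equation}
\label{eq_koszul}
  \kappa v-B'Bv=\iota_{v_2}\iota_{v_1}(B'\wedge v)\qquad(v\in V).
\end{equation}
Finally, we define two divergence-free vector fields on $Y$ by
\[
  P_B=(Ba)\cdot\partial_b,\qquad Q_B=(Bb)\cdot\partial_a.
\]

\begin{lem}
\label{lem_parts}
Fix $\phi\in C_c^\infty(Y)$, an even integer $n\geq2$ and decomposable
bivectors $B,B_0$. For $\gamma\in\Gamma$, let $\psi=\phi\circ\gamma^{-1}$,
$B'=\gamma B_0$ and $\kappa=\kappa(B,B')$. Then, uniformly in $\gamma$ and
$t\geq0$,
\begin{multline*}
  \int_YP_B^n\phi\cdot(Q_{B'}^n\psi)\circ g_t
  =\Pi_n\Bigl(\frac{\mathrm d}{\mathrm dt}\Bigr)
  \Bigl(\kappa^ne^{-2nt}\int_Y\phi\cdot\psi\circ g_t\Bigr)
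  \\
  +O\Bigl(\int_{\supp\phi\,\cap\,g_{-t}\supp\psi}\theta_t^{n+1}\Bigr).
\end{multline*}
\end{lem}
\begin{proof}
Fix $\gamma$ and $t$. Write $P=P_B$, $Q=e^{-2t}Q_{B'}$, $k=e^{-2t}\kappa$,
$M=e^{-2t}B'B$ and $M'=e^{-2t}BB'$. By \eqref{eq_BB},
\begin{equation}
\label{eq_sl2}
\begin{gathered}
  H:=[P,Q]=(Ma)\cdot\partial_a-(M'b)\cdot\partial_b,\\
  [H,P]=2kP,\qquad[H,Q]=-2kQ.
\end{gathered}
\end{equation}
We split $H$ as $kL+H_1-H_2$, where $L$ generates $g_t$ and
\[
  H_1=((M-k)a)\cdot\partial_a,\qquad H_2=((M'-k)b)\cdot\partial_b.
\]
The fields $L$, $H_1$, $H_2$ commute with each other, hence with $g_t$.
Moreover, for any function $u$, we have
$Q(u\circ g_t)=(Q_{B'}u)\circ g_t$ and $P(u\circ g_t)=(e^{-2t}Pu)\circ g_t$.

\smallskip

\emph{First step: sizes of the vector fields.}
Let $x\in\supp\phi$ be such that $x'=g_tx\in\supp\psi$. Let $(a,b)$ and
$(a',b')=(e^ta,e^{-t}b)$ be their coordinates, and let
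$\theta=\theta_t(x)$. By compactness and $\Gamma$-equivariance, the
following objects are uniformly bounded for $\norm\cdot_x$: the form
$\pair\cdot\cdot$, the vectors $a$ and $b$, the projections of the splitting
$V=\R a\oplus\R b\oplus V^0_x$, the two factors of $B$, and each derivative
of $\phi$ at $x$. The same holds for $\norm\cdot_{x'}$ with $a'$, $b'$, $B'$
and $\psi$.

Write $B'=\beta\,a'\wedge b'+a'\wedge u_1+b'\wedge u_2+B''$, where
$\beta\in\R$, $u_1,u_2\in V^0_x$ and $B''\in\bigwedge^2V^0_x$ are bounded
for $\norm\cdot_{x'}$. For $\norm\cdot_x$, the vectors $e^{-t}u_i$ are
$O(\theta)$ and $e^{-2t}B''$ is $O(\theta^2)$. Since $e^{-t}\leq\theta$, we
get $e^{-2t}B'=a\wedge e^{-t}u_1+O(\theta^2)$, and so
$e^{-2t}B'\wedge a=O(\theta^2)$. With \eqref{eq_koszul}, and the symmetric
argument for $B$, we obtain
\begin{align*}
  \norm{e^{-2t}B'}_x&\leq C\theta,& \norm{(M-k)a}_x&\leq C\theta^2,\\
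  \norm{e^{-2t}B}_{x'}&\leq C\theta,& \norm{(M'-k)b'}_{x'}&\leq C\theta^2.
\end{align*}
In particular, $k$, $M$ and $M'$ are $O(\theta)$ for both norms.

Applying $j$ linear vector fields with matrices of size $O(\theta)$ to a
function with bounded derivatives produces a function whose value and
differential are $O(\theta^j)$. If the last field applied is $O(\theta^2)$
at the point under consideration, the value is even $O(\theta^{j+1})$.
Hence, for $1\leq j\leq n$ and $0\leq l\leq n$,
\begin{align}
\label{eq_size1}
  |Q^j\phi(x)|&\leq C\theta^j,&
  |H^lP^j(\psi\circ g_t)(x)|&\leq C\theta^{l+j},\\
\label{eq_size2}
  |H_1^j\phi(x)|&\leq C\theta^{j+1},&
  |H_2^jL^l(\psi\circ g_t)(x)|&\leq C\theta^{j+1}.
\end{align}

\emph{Second step: reordering.}
The relations \eqref{eq_sl2} give the classical identity
\[
  P^nQ^n=n!\prod_{i=0}^{n-1}(H-ik)+\sum_{j=1}^nQ^j\,p_j(H,k)\,P^j,
\]
where $p_j$ is a homogeneous polynomial of degree $n-j$ depending only on
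$n$ and $j$. (The first term is the action of $P^nQ^n$ on a highest weight
vector.) As $n$ is even, the integral to be estimated is
$\int\phi\cdot P^nQ^n(\psi\circ g_t)$. The term of index $j\geq1$
contributes $\pm\int Q^j\phi\cdot p_j(H,k)P^j(\psi\circ g_t)$. By
\eqref{eq_size1}, this integrand is $O(\theta^{n+j})$, so it belongs to the
error term.

\smallskip

\emph{Third step: the main term.}
By \eqref{eq_BB}, the divergence of $H_1$ is $(2-d)k$. Hence the transpose
of $\tilde H_1=H_1+(2-d)k$ is $-H_1$. Write
\[
  H-ik=k(L+d-2-i)+\tilde H_1-H_2,
\]
expand the product over $i$ of these commuting operators, and move the
factors $\tilde H_1$ onto $\phi$. By \eqref{eq_size2}, every term containing
a factor $\tilde H_1$ or $H_2$ has an integrand $O(\theta^{n+1})$. The
remaining term is
\[
  n!\,\kappa^ne^{-2nt}\prod_{i=0}^{n-1}
  \Bigl(\frac{\mathrm d}{\mathrm dt}+d-2-i\Bigr)\int\phi\cdot\psi\circ g_t.
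\]
Moving $e^{-2nt}$ to the right of the derivatives replaces
$\frac{\mathrm d}{\mathrm dt}$ by $\frac{\mathrm d}{\mathrm dt}+2n$, which
gives $\Pi_n$.
\end{proof}

\subsection{Proof of Proposition \ref{prop_corr}}

Choose a basis $(e_i)$ of $V$, and let $B$ and $B_0$ run over the bivectors
$e_i\wedge e_j$, $i<j$. Set
\[
  f_1=\sum_{\gamma\in\Gamma}\sum_B(P_B^n\phi)\circ\gamma^{-1},\qquad
  f_2=\sum_{\gamma\in\Gamma}\sum_{B_0}(Q_{B_0}^n\phi)\circ\gamma^{-1}.
\]
We have $(Q_{B_0}^n\phi)\circ\gamma^{-1}
=Q_{\gamma B_0}^n(\phi\circ\gamma^{-1})$. Unfold the sum defining $f_1$, and
apply Lemma \ref{lem_parts} to each term. Up to a positive constant factor,
which we absorb in $f_1$, this gives \eqref{eq_corr} with
\[
  G(t)=e^{-2nt}\sum_{\gamma\in\Gamma}\sum_{B,B_0}\kappa(B,\gamma B_0)^n
  \int_Y\phi\cdot\phi\circ\gamma^{-1}\circ g_t.
\]
Indeed, the sum is finite locally in $t$, and the error terms add up as
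claimed because the sets $\gamma\supp\phi$ have bounded overlap and
$\theta_t$ is invariant under scaling. The function $G$ and its derivatives
are bounded, since $e^{-2t}\kappa=O(1)$ whenever the supports meet.

Let $x\in\supp\phi$ with $g_tx\in\gamma\supp\phi$. The $B$ form a uniformly
well-conditioned basis of $\bigwedge^2V$ for $\norm\cdot_x$, and so do the
$\gamma B_0$ for $\norm\cdot_{g_tx}$. As $\kappa$ is nondegenerate on
$\bigwedge^2p(V)$, the number $\max_{B,B_0}|\kappa(B,\gamma B_0)|$ is
comparable to the norm of the identity of $\bigwedge^2p(V)$ from the norm at
$x$ to the norm at $g_tx$. On $p(V)=\R a\oplus\R b\oplus V^0_x/R$, the
identity multiplies the norms of $a$ and $b$ by factors comparable to
$e^{-t}$ and $e^t$, and acts as $\Ab_t(x)$ on the last summand. Moreover
$c\leq\norm{\Ab_t(x)}\leq e^t$, because $\Ab_t(x)$ is symplectic. The maximum
is therefore comparable to $e^t\norm{\Ab_t(x)}$. Since $n$ is even, all the
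terms of $G$ are nonnegative, and \eqref{eq_G} follows. \qed

\section{Recurrence and upper bounds on the moments}
\label{sec_recurrence}

\subsection{Background on the Teichm\"uller flow}

For $x\in X$, let $W^u(x)$ and $W^s(x)$ be the connected components of $x$
in $\{y\in X\st b_y=b_x\}$ and $\{y\in X\st a_y=a_x\}$. The norms
$\norm\cdot_x$ define a Finsler metric. Let $W^u_r(x)$ be the ball of radius
$r$ for the induced path metric on $W^u(x)$, and let $\epsilon=1/100$. Let
$\sys(x)$ be the length of the shortest saddle connection of $x$. We take
the following facts from \cite{AG}.

\begin{itemize}
\item[(P1)] \cite[Proposition 4.1, Remark 4.4]{AG}. The unstable leaves
carry a smooth $\Gamma$-equivariant family of measures $\mu_u$, proportional
to Lebesgue measure in the coordinate $a$, with
$\mu_u(g_tE)=e^{dt}\mu_u(E)$.

\item[(P2)] \cite[Lemma 5.2, Propositions 5.3 and 5.5]{AG}. For $t\geq0$,
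the map $g_t$ does not expand stable leaves and $g_{-t}$ does not expand
unstable leaves. Along a path of length $\ell$, the norms change by a factor
at most $e^\ell$. For $\epsilon\leq r\leq4\epsilon$ and $x$ in a compact
set, $\mu_u(W^u_r(x))\asymp1$. Also, $\log\sys$ is Lipschitz \cite{AGY}, so
closed bounded neighborhoods of compact sets are compact.

\item[(P3)] \cite[Proposition 4.3]{AG}, based on \cite{For}. For every
compact set $K$ there is $T(K)>0$ such that, if $(g_rx)_{0\leq r\leq t}$
spends a time at least $jT(K)$ in $K$ for an integer $j$, then $Dg_t(x)$
contracts stable vectors and expands unstable vectors by a factor at least
$2^j$. In particular $\norm{A_t(x)}\leq2^{-j}e^t$. (The statement there is
for $j=1$ and endpoints in $K$. The general case follows by cutting the
orbit and using (P2).)

\item[(P4)] \cite[Proposition 6.1, Lemma 6.4]{AG}, based on
\cite{EM01, Ath}. Let $\delta\in(0,1/4)$ and
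$\boV_\delta=\max(\sys^{-1-\delta},1)$. There is $C_\delta$ such that, for
all $x\in X$ and $t\geq0$, both $\int_0^1\boV_\delta(g_th_rx)\dd r$ and the
$\mu_u$-average of $\boV_\delta\circ g_t$ on $W^u_\epsilon(x)$ are at most
$C_\delta e^{-(1-2\delta)t}\boV_\delta(x)+C_\delta$.
\end{itemize}

We need a large deviation estimate of a known type, compare
\cite{Ath, AAE}.

\begin{lem}
\label{lem_LD}
Let $\delta\in(0,1/4)$. There exist $T\geq1$, $C>0$ and a compact set
$K_\delta$ such that the sets
\[
  \boE_m=\bigl\{y\in X\st\#\{0\leq j<m\st g_{jT}y\in K_\delta\}
  \leq\delta m+1\bigr\}
\]
satisfy
$\Leb\{r\in[0,1]\st h_rx\in\boE_m\}\leq Ce^{-(1-4\delta)mT}\boV_\delta(x)$
for all $x\in X$ and $m\geq0$.
\end{lem}
\begin{proof}
Take $T$ large, with $e^{2T}$ an integer. Let
$K_\delta=\{\boV_\delta\leq e^T\}$, $\omega=\min(1,e^{-T}\boV_\delta)$, and
\[
  S_m=\int_0^1\boV_\delta(g_{mT}h_rx)\prod_{j<m}\omega(g_{jT}h_rx)\dd r.
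\]
By (P4), every $y\in X$ satisfies
\begin{equation}
\label{eq_drift}
  \omega(y)\int_0^1\boV_\delta(g_Th_ry)\dd r
  \leq2C_\delta e^{-(1-2\delta)T}\boV_\delta(y).
\end{equation}
Cut $[0,1]$ into intervals of length $e^{-2mT}$. Since
$\boV_\delta(h_ry)\leq(1+|r|)^2\boV_\delta(y)$, the functions
$\boV_\delta(g_{mT}h_rx)$ and $\prod_{j\leq m}\omega(g_{jT}h_rx)$ vary by at
most an absolute factor on each interval. Apply \eqref{eq_drift} to
$y=g_{mT}h_{r_0}x$, for $r_0$ the left endpoint of an interval, and sum over
the intervals. This gives $S_{m+1}\leq C'e^{-(1-2\delta)T}S_m$, with $C'$
independent of $T$. If $T$ is large enough, we get
$S_m\leq4e^{-(1-3\delta)mT}\boV_\delta(x)$. When $h_rx\in\boE_m$, the
integrand of $S_m$ is at least $e^{-(\delta m+1)T}$. The lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop_upper}}

Fix $\delta$, and let $T$ and $K_\delta$ be given by Lemma \ref{lem_LD}. Let
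$K$ be compact and $m=\lfloor t/T\rfloor$. As $\mu$ is $h_r$-invariant, the
lemma gives $\mu(K\cap\boE_m)\leq Ce^{-(1-4\delta)t}$. On this set we use
$\norm{\Ab_t}\leq e^t$. An orbit of length $t$ starting outside $\boE_m$
spends a time at least $\delta mT$ in the compact set $g_{[0,T]}K_\delta$.
By (P3), it satisfies $\norm{\Ab_t}\leq Ce^{(1-\eta)t}$, where $\eta>0$
depends only on $\delta$. Hence $\Lambda(q)\leq q-\min(1-4\delta,\eta q)$,
and $s(q)\leq4\delta$ for large $q$. \qed

\subsection{Proof of Proposition \ref{prop_rel}}

Let $\Lambda'=\max(\Lambda(q),q-1)\geq0$. The rotation $\varrho$ of angle
$\pi/2$ preserves $\mu$ and the norms, and conjugates $g_t$ to $g_{-t}$, so
that $\norm{A_t(x)^{-1}}=\norm{A_t(\varrho g_tx)}$. It is therefore enough
to show, for every compact set $K$, that
$\int_{K\cap g_{-t}K}\norm{A_t}^q\dd\mu$ grows at exponential rate at most
$\Lambda'$. Fix $\delta$, $T$ and $K_\delta$ as in Lemma \ref{lem_LD}.
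Enlarging $K$, we may assume that $K\supset K_\delta$ and that $t=mT$.

Let $x\in K\cap g_{-mT}K$. Let $0=j_0<\dots<j_l=m$ be the integers
$j\in[0,m]$ with $g_{jT}x\in K$, and let $x_i=g_{j_iT}x$. Given $w\in V^0_x$
with $\norm w_x=1$, write $w=w_i+\rho_i$ with $\rho_i\in R$ and
$\norm{w_i}_{x_i}=|w|_{x_i}$. Then $\norm{\rho_0}_x\leq2$ and, by
\eqref{eq_lip},
\[
  \norm{w_{i+1}}_{x_{i+1}}\leq\norm{w_i}_{x_{i+1}}
  \leq e^{(j_{i+1}-j_i)T}\norm{\Ab_{j_iT}(x)}.
\]
This also bounds $\rho_{i+1}-\rho_i=w_i-w_{i+1}$, up to a factor $2$. The
group $\Gamma$ acts on $\ker p$ through permutations of $\Sigma$, so the
norms $\norm\cdot_y$, $y\in K$, are uniformly equivalent on $R$. Summing
over $i$, we get
\[
  \norm{A_{mT}(x)}\leq C\sum_{i<l}e^{(j_{i+1}-j_i)T}\norm{\Ab_{j_iT}(x)}.
\]
Since $x_i\in K\cap\boE_{j_{i+1}-j_i}$, it follows that
\[
  \int_{K\cap g_{-mT}K}\norm{A_{mT}}^q\dd\mu
  \leq Cm^q\sum_{j+k\leq m}e^{qkT}
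  \int_{K\cap g_{-jT}(K\cap\boE_k)}\norm{\Ab_{jT}}^q\dd\mu.
\]
In the last integral, replace $x$ by $h_{re^{-2jT}}x$ and average over
$r\in[0,1]$. This replaces $g_{jT}x$ by $h_rg_{jT}x$, and changes
$\norm{\Ab_{jT}}$ by a factor at most $4$, by \eqref{eq_lip}. With
$K_1=h_{[-1,0]}K$, Lemma \ref{lem_LD} bounds this integral by
\[
  Ce^{-(1-4\delta)kT}\int_{K_1\cap g_{-jT}K_1}\norm{\Ab_{jT}}^q\dd\mu
  \leq Ce^{-(1-4\delta)kT}e^{(\Lambda(q)+\delta)jT}.
\]
The total is at most $Cm^{q+2}e^{(\Lambda'+4\delta)mT}$, and $\delta$ is
arbitrary. \qed

\section{A lower bound on the moments}
\label{sec_lower}

This section proves Proposition \ref{prop_lower}. We will have to compare
vectors based at different points. For $w\in V$ and $y\in X$, let
\[
  w_y=w-\pair w{b_y}a_y-\pair{a_y}wb_y
\]
be the projection of $w$ to $V^0_y$. It does not change when $y$ moves in
its $\SL$-orbit, and it fixes $R$ pointwise. Suppose that $w\in V^0_x$, and
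that $b_y=b_x$ or $a_y\in\R a_x$. Then $w_y-w$ is a multiple of $b_x$ or of
$a_x$ respectively, so $(w_y)_x=w$. The projections are bounded on compact
sets. Hence, in both cases, (P2) gives
\begin{equation}
\label{eq_distortion}
  |w_y|_y\asymp|w|_x
  \quad\text{if $x$ is in a fixed compact set and $\mathrm{dist}(x,y)\leq1$.}
\end{equation}
Note also that $(w_y)_{y'}=w_{y'}$ if $w\in V^0_x$ and $y,y'\in W^u(x)$.

\subsection{Twisting along a cylinder}

Let $\hat X$ be the set of pairs $(x,\boC)$, where $x\in X$ and $\boC$ is a
maximal cylinder of $x$ with oriented core curve $\alpha$. Cylinders persist
under small deformations, so $\hat X$ is a manifold and $\hat X\to X$ is a
local diffeomorphism. We pull $\tilde\mu$ back to $\hat X$. Since $\alpha$
is homologous to a sum of saddle connections with the same direction, we
have
\begin{equation}
\label{eq_core}
  |v(\alpha)|\leq\norm v_x\,|\Phi(x)(\alpha)|\qquad(v\in V).
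\end{equation}

The holonomy of $\alpha$ is an equivariant submersion from $\hat X$ to
$\R^2\setminus\{0\}$. Let $Z$ be the fiber above $(1,0)$. Choose
$\tau_v\in\SL$, depending smoothly on $v\neq0$, that sends $(1,0)$ to $v$.
Then $(v,z)\mapsto\tau_vz$ identifies $(\R^2\setminus\{0\})\times Z$ with
$\hat X$. Both $\tilde\mu$ and $\mathrm dv$ are $\SL$-invariant, so in these
coordinates $\tilde\mu=\mathrm dv\otimes\mu_Z$, where $\mu_Z$ is a smooth
positive measure on $Z$, invariant under $\Gamma$ and $h_r$. The number of
cylinders of circumference at most $1$ is $\mu$-integrable \cite{Vee, EM01}.
Therefore $\mu_Z(Z/\Gamma)<\infty$.

Say that $(x,\boC)$ is \emph{generic} if every saddle connection parallel to
$\boC$ defines a linear form on $V$ that is proportional to $\alpha$ (this
is the parallelism along $Y$ of \cite{Wri}). Two homology classes that are
not proportional on $V$ have parallel holonomies only on a null set. So the
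generic points form an $\SL$-invariant set of full measure, and
$\mu_Z$-almost every point of $Z$ is generic.

The horocycle flow twists a horizontal cylinder at linear speed. We need to
know that the resulting growth is visible in absolute cohomology. The limit
class in the next proof is of the kind that generates the tremors of
\cite{CSW}.

\begin{lem}
\label{lem_twist}
Let $Z_0\subset Z$ be a $\Gamma$-invariant set of generic points, compact
mod $\Gamma$, and let $c_0>0$. There exist $c,r_0>0$ such that, if
$(x,\boC)\in Z$, $|r|\geq r_0$ and $h_r(x,\boC)\in Z_0$, then every $w\in V$
with $\norm w_x\leq1$ and $|w(\alpha)|\geq c_0$ satisfies
$|w|_{h_rx}\geq c|r|$.
\end{lem}
\begin{proof}
Otherwise there are $(x_k,\boC_k)$, $r_k$ and $w_k$ as in the statement,
with $|r_k|\to\infty$, such that $u_k=w_k/r_k$ and $y_k=h_{r_k}x_k$ satisfy
$|u_k|_{y_k}\to0$. By \eqref{eq_lip}, $\norm{u_k}_{y_k}$ is bounded. After
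applying elements of $\Gamma$ and extracting, we may assume that
$(y_k,\boC_k)$ converges to $(y,\boC)\in Z_0$, that the class $\alpha$ is
independent of $k$, that $u_k\to u$, and, by \eqref{eq_core}, that
$w_k(\alpha)\to\beta\neq0$. We have $u\in R$. Hence there is a function
$\varphi:\Sigma\to\R$ such that $u$ takes the value
$\varphi(\xi')-\varphi(\xi)$ on any path from $\xi$ to $\xi'$.

A saddle connection $\sigma$ of $y$ is also one of $y_k$ and of $x_k$ for
large $k$. Its length on $x_k$ is $|r_k|\,|b_{y_k}(\sigma)|+O(1)$. As
$\norm{w_k}_{x_k}\leq1$, we get in the limit
\begin{equation}
\label{eq_dominated}
  |u(\sigma)|\leq|b_y(\sigma)|.
\end{equation}
The flat geodesic in a homotopy class of paths between two points of
$\Sigma$ is a chain of saddle connections. It minimizes the total vertical
variation in this class, since in the universal cover it crosses each
regular horizontal leaf at most once. So $|\varphi(\xi')-\varphi(\xi)|$ is
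at most the vertical variation of any path from $\xi$ to $\xi'$.

The horizontal saddle connections cut $y$ into finitely many cylinders
$\boC_i$ and minimal components \cite{Str}. By \eqref{eq_dominated},
$\varphi$ takes the same value at both ends of a horizontal saddle
connection. It also takes the same value at all points of $\Sigma$ in the
closure of a minimal component, because they can be joined with arbitrarily
small vertical variation by following a dense leaf. We can thus extend
$\varphi$ to a continuous function on $S$ that is constant on each minimal
component, and an affine function of the height on each cylinder. The
integral over $S$ of its vertical derivative vanishes. If $\ell_i$ is the
circumference of $\boC_i$, and $\sigma_i$ is a saddle connection crossing
$\boC_i$ from bottom to top, this reads
\begin{equation}
\label{eq_stokes}
  \sum_i\ell_i\,u(\sigma_i)=0.
\end{equation}

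Let us compute $u(\sigma_i)$. As $(y,\boC)$ is generic and $\alpha$ has
holonomy $(1,0)$ on $y_k$, the horizontal saddle connections of $y$ stay
horizontal on $y_k$. Moreover, the core curve $\alpha_i$ of $\boC_i$ equals
$\ell_i\alpha$ as a linear form on $V$. So $\boC_i$ is a horizontal cylinder
of circumference $\ell_i$ on $y_k$ and on $x_k$, still crossed by
$\sigma_i$, and its height $\eta_{i,k}$ tends to its height $\eta_i$ on $y$.
For every integer $j$, the class $\sigma_i+j\alpha_i$ is represented by a
saddle connection crossing $\boC_i$. Its length on $x_k$ is bounded if
$j\ell_i=r_k\eta_{i,k}+O(1)$. Therefore
$w_k(\sigma_i)=-r_k\eta_{i,k}w_k(\alpha)+O(1)$, and
$u(\sigma_i)=-\beta\eta_i$. Now \eqref{eq_stokes} gives
$\beta\sum\ell_i\eta_i=0$. This is absurd, since $\boC$ is one of the
$\boC_i$.
\end{proof}

\subsection{Long excursions}

\begin{lem}
\label{lem_excursion}
Let $K$ be compact. There exist a compact set $K_1$, $c>0$ and an integer
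$j_0\geq1$ with the following property. For all $x\in K$ and $w\in V^0_x$
with $|w|_x=1$, there are a class $\alpha\in H_1(S;\Z)$ and sets
$E_j\subset W^u_{2\epsilon}(x)$, for integers $j\geq j_0$, such that
$\mu_u(E_j)\geq ce^{-j}$ and every $y\in E_j$ satisfies:
\begin{enumerate}
\item $g_jy\in K_1$ and $|w_y|_{g_jy}\geq ce^j$;
\item $\alpha$ is the core of a cylinder of $y$, with
$e^ja_y(\alpha)\in[1/2,4]$ and $e^{-j}|b_y(\alpha)|\leq1/2$.
\end{enumerate}
\end{lem}
\begin{proof}
Adding an element of $R$ to $w$, we may assume $\norm w_x=|w|_x=1$. Such
pairs $(x,w)$ form a set that is compact mod $\Gamma$. It suffices to treat
those in a neighborhood of a given pair $(x^0,w^0)$.

\smallskip

\emph{First step: choice of the cylinder.}
Write $b=b_{x^0}$. The directions of cylinders are dense on every
translation surface \cite{Mas}. So, for some $|r|<\epsilon/2$, the surface
$h_rx^0\in W^u_{\epsilon/2}(x^0)$ has a vertical cylinder $\boC$. Let
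$\alpha$ be its core, with $b(\alpha)>0$. For $y\in W^u(x^0)$,
\[
  w^0_y(\alpha)=w^0(\alpha)-\pair{a_y}{w^0}\,b(\alpha).
\]
Since $w^0\notin R$, there is $u\in V^0_{x^0}$ with $\pair u{w^0}\neq0$.
Moving $a_y$ in the direction $u-\frac{u(\alpha)}{b(\alpha)}b$ preserves the
area and $a_y(\alpha)$, but changes $w^0_y(\alpha)$. Hence there is
$y^0\in W^u_\epsilon(x^0)$ on which $\boC$ is a vertical cylinder and
$w^0_{y^0}(\alpha)\neq0$.

For $x$ close to $x^0$ and $y'\in X$ close to $y^0$, let $\pi_x(y')$ be the
point close to $y^0$ with coordinates $(a_{y'}/\pair{a_{y'}}{b_x},\,b_x)$.
It is obtained from $y'$ by a small move along $W^s$ and a small move along
the flow. Choose a small neighborhood $U$ of $y^0$ in $X$. For $(x,w)$ close
enough to $(x^0,w^0)$, for $y'\in U$, and with $y=\pi_x(y')$ and
$w'=(w_y)_{y'}$, we then have:
\begin{itemize}
\item $y\in W^u_{2\epsilon}(x)$, the cylinder $\boC$ persists on $y$ and
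$y'$, and $\pair{a_{y'}}{b_x}\in[1/2,2]$;
\item $\mathrm{dist}(g_ty,g_ty')\leq1$ for all $t\geq0$, by (P2);
\item $\norm{w'}_{y'}\leq C$ and $|w'(\alpha)|\geq c$, since $w'$ is close
to $w^0_{y^0}$.
\end{itemize}
Moreover, $\pi_x:U\to W^u(x)$ is a submersion depending smoothly on $x$, so
$\mu_u(\pi_xF)\geq c\tilde\mu(F)$ for $F\subset U$.

\smallskip

\emph{Second step: excursions starting in $U$.}
Write $(y^0,\boC)=\tau_{v^0}z^0$, with $v^0=(0,b(\alpha))$ and $z^0\in Z$.
Choose relatively compact open neighborhoods $O$ of $v^0$ in
$\R^2\setminus\{0\}$ and $Z_1$ of $z^0$ in $Z$, such that the points
$\tau_vz$, for $v\in O$ and $z\in Z_1$, have the form $(y',\boC)$ with
$y'\in U$. We identify them with points of $U$. The measure $\mu_Z$ is
$h_r$-invariant, finite mod $\Gamma$, and carried by generic points. By
inner regularity, there is a set $Z_0$ as in Lemma \ref{lem_twist} such that
\[
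  \mu_Z\{z\in Z_1\st h_rz\in Z_0\}\geq\mu_Z(Z_1)/2
  \qquad\text{for all }r\in\R.
\]

For large $j$, the set $O_j=\{(v_1,v_2)\in O\st e^jv_1\in[1,2]\}$ has area
at least $ce^{-j}$. For $v\in O_j$, the vectors $v$ and $g_jv$ stay in a
fixed compact subset of $\R^2\setminus\{0\}$. The matrix
$\tau_{g_jv}^{-1}g_j\tau_v$ fixes $(1,0)$. It is therefore equal to
$h_{r(v,j)}$, with $|r(v,j)|\asymp e^j$. Let
\[
  F_j=\{\tau_vz\st v\in O_j,\ z\in Z_1,\ h_{r(v,j)}z\in Z_0\}\subset U.
\]
Then $\tilde\mu(F_j)\geq ce^{-j}$. For $y'=\tau_vz\in F_j$, the point
$g_jy'=\tau_{g_jv}h_{r(v,j)}z$ lies in a fixed compact set. Lemma
\ref{lem_twist}, applied to a fixed multiple of $w'$, gives with
\eqref{eq_lip} that $|w'|_{g_jy'}\geq ce^j$ for large $j$.

\smallskip

\emph{Third step: conclusion.}
Let $E_j=\pi_x(F_j)$. It has measure at least $ce^{-j}$, and (2) holds for
large $j$ by the definition of $O_j$. As $g_jy$ is within distance $1$ of
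$g_jy'$, it lies in a fixed compact set $K_1$, and \eqref{eq_distortion}
gives $|w_y|_{g_jy}\asymp|w'|_{g_jy'}$. This proves (1).
\end{proof}

\subsection{Proof of Proposition \ref{prop_lower}}

In this proof, $q\geq1$ and all the constants are independent of $q$. With
the notation of (P4), let $K=\{\boV_{1/8}\leq20C_{1/8}\}$. It is compact,
with nonempty interior by (P4). Let $K'$ be its closed $1$-neighborhood, and
let $K_1$ and $j_0$ be given by Lemma \ref{lem_excursion} for $K$. For
$x\in X$ and $w\in V^0_x$, define
\[
  I^r_t(x,w)=\int_{W^u_r(x)}1_{K'}(g_ty)\,|w_y|_{g_ty}^q\dd\mu_u(y),
  \qquad
  J_t=\inf_{x\in K,\ |w|_x=1}I^{4\epsilon}_t(x,w).
\]
By \eqref{eq_distortion}, $J_0>0$.

Orbit segments will be concatenated as follows. Let $E\subset W^u(x)$ be
such that $g_{t'}E$ lies in $K\cup K_1$, let $r\leq4\epsilon$, and let
$\tilde E=\bigcup_{y\in E}g_{-t'}W^u_r(g_{t'}y)$. Then
\begin{equation}
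\label{eq_concat}
  \int_EI^r_t(g_{t'}y,w_y)\dd\mu_u(y)
  \leq C\int_{\tilde E}1_{K'}(g_{t+t'}y')\,|w_{y'}|_{g_{t+t'}y'}^q\dd\mu_u(y').
\end{equation}
Indeed, by (P1), $I^r_t(g_{t'}y,w_y)$ is $e^{dt'}$ times the integral of the
last integrand over $g_{-t'}W^u_r(g_{t'}y)$. For a given $y'$, the set of
$y\in E$ for which this domain contains $y'$ has measure at most
$Ce^{-dt'}$, by (P1) and (P2). So \eqref{eq_concat} follows from Fubini's
theorem.

\smallskip

\emph{First step: there is an integer $t_1\geq 1$ such that}
\begin{equation}
\label{eq_return}
  I^{2\epsilon}_{t+t_1}(x,w)\geq c^q\,|w|_x^q\,J_t
  \qquad(x\in K_1,\ w\in V^0_x,\ t\geq0).
\end{equation}
By (P4), there is $t_0$ such that, for $x\in K_1$ and $t\geq t_0$, at most a
tenth of the points $y\in W^u_\epsilon(x)$ have $g_ty\notin K$. Take an
integer $t_1\geq t_0+4T(K')$. Let $E$ be the set of $y\in W^u_\epsilon(x)$
such that $g_{t_1}y\in K$, and whose orbit spends a time at least $2T(K')$
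in $K$ during $[0,t_1]$. By Markov's inequality, $E$ has relative measure at
least $1-\frac1{10}-\frac15$.

Let $y\in E$. By (P2), the backward orbit of length $t_1$ of any point of
$W^u_{4\epsilon}(g_{t_1}y)$ spends a time at least $2T(K')$ in $K'$. By
(P3), $g_{-t_1}$ maps this ball into
$W^u_\epsilon(y)\subset W^u_{2\epsilon}(x)$. Moreover,
$|w_y|_{g_{t_1}y}\geq c|w|_x$ by \eqref{eq_lip} and \eqref{eq_distortion}.
Applying \eqref{eq_concat} with $t'=t_1$ and $r=4\epsilon$, we obtain
\eqref{eq_return}.

\smallskip

\emph{Second step: for every integer $m\geq0$,}
\begin{equation}
\label{eq_renewal}
  J_m\geq c^q\sum_{j_0\leq j\leq m-t_1}e^{(q-1)j}J_{m-t_1-j}.
\end{equation}
Let $x\in K$ and $|w|_x=1$, and let $\alpha$ and $E_j$ be given by Lemma
\ref{lem_excursion}. By (P2), the set
$\tilde E_j=\bigcup_{y\in E_j}g_{-j}W^u_{2\epsilon}(g_jy)$ is contained in
$W^u_{4\epsilon}(x)$. Let $y\in E_j$ and
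$g_jy'\in W^u_{2\epsilon}(g_jy)$. Then
$\norm{e^j(a_{y'}-a_y)}_{g_jy}\leq e^{2\epsilon}-1$ by (P2), and $\alpha$
has length at most $2e^ja_y(\alpha)$ on $g_jy$. By \eqref{eq_core}, it
follows that $e^ja_{y'}(\alpha)\in[1/4,8]$. Hence a point belongs to at most
four of the sets $\tilde E_j$. Applying \eqref{eq_concat} with $t'=j$ and
$r=2\epsilon$, we get
\[
  I^{4\epsilon}_m(x,w)\geq c\sum_{j_0\leq j\leq m-t_1}
  \int_{E_j}I^{2\epsilon}_{m-j}(g_jy,w_y)\dd\mu_u(y).
\]
By \eqref{eq_return} and Lemma \ref{lem_excursion}, the term of index $j$ is
at least $c^qe^{-j}e^{qj}J_{m-t_1-j}$. This proves \eqref{eq_renewal}.

\smallskip

\emph{Third step: growth of $J_m$.}
For $\zeta\in(0,1]$, let $\hat J(\zeta)=\sum_{m\geq0}J_me^{-(q-1+\zeta)m}$.
It belongs to $(0,\infty]$. By \eqref{eq_renewal},
\[
  \hat J(\zeta)\geq c^qe^{-qt_1}\Bigl(\sum_{j\geq j_0}e^{-\zeta j}\Bigr)\hat J(\zeta)
  \geq\frac{c_1^q}{\zeta}\,\hat J(\zeta),
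\]
for some $c_1\in(0,1)$ independent of $q$ and $\zeta$. Thus
$\hat J(\zeta)=\infty$ whenever $\zeta<c_1^q$, and
\begin{equation}
\label{eq_growth}
  \limsup_{m\to\infty}\frac1m\log J_m\geq q-1+c_1^q.
\end{equation}

Finally, for every $x\in K$, \eqref{eq_distortion} gives
\[
  J_m\leq C^q\int_{W^u_{4\epsilon}(x)}1_{K'}(g_my)\,\norm{\Ab_m(y)}^q\dd\mu_u(y).
\]
Let $x$ run over a small disk in $K$ transverse to the unstable foliation,
on which $x\mapsto b_x$ is injective. The balls $W^u_{4\epsilon}(x)$ are
disjoint. Their union is contained in $K'$ and is relatively compact in $X$,
so it projects to $X/\Gamma$ with bounded multiplicity. Integrating over the
disk, we get $J_m\leq C^q\int_{K'\cap g_{-m}K'}\norm{\Ab_m}^q\dd\mu$.
Together with \eqref{eq_growth}, this shows that
$\Lambda(q)\geq q-1+c_1^q$. \qed

\end{document}
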